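\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\mg}{\mathbf{m}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{corollary}{Corollary}[section]

\begin{document}

\title{Band edges in a three-dimensional periodic medium with a centre of inversion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Subjects:} Spectral Theory, Mathematical Physics\\

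{\bf Abstract:} We study the quasi-momenta at which a periodic Schr\"odinger operator reaches an edge of a spectral gap. In dimension two, Filonov and Kachkovskiy proved that there are finitely many of them. In dimension three, this was known for generic potentials. We prove it for every smooth real potential with a centre of inversion, on any lattice of $\R^3$ and at every gap, with no genericity or smallness assumption. For the same potentials, we then show that all the critical points of a simple band are isolated, and that a band extremum can be attained on an infinite set only where two bands have a conical contact. These results follow from a single property: at a fixed energy, the complex quasi-momenta which carry a Bloch wave with zero current form a discrete set. We obtain it by an asymptotic analysis at large imaginary quasi-momentum, in which the limit problems are Hill equations.

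\section{Introduction}

Many properties of a crystal are governed by the Bloch waves whose energy is close to an edge of a spectral gap. In a semiconductor, for instance, the charge carriers are described as living in a finite number of ``valleys'' of the Brillouin zone. The same picture underlies the mathematical study of Green's functions, impurity states and Liouville theorems at a gap edge (see \cite{Kuchment16,Kuchment23}). It presupposes that the edge is attained at finitely many quasi-momenta, and not along a curve. This is not a consequence of periodicity alone, since it fails for some discrete Schr\"odinger operators \cite[Section 7]{FK18}.

For $-\Delta+V$ in $\R^d$, the bottom of the spectrum is attained at a single point \cite{KirschSimon}. For the other edges, two kinds of results are available. The first kind concerns generic potentials. After the works \cite{CdV,KloppRalston}, Tao and Yang \cite{TaoYang} recently proved that, for $V$ in a residual subset of $L^\infty$, every gap edge is simple, isolated and nondegenerate, in any dimension. This does not decide the question for a given potential, nor for potentials with a prescribed symmetry, which form a nowhere dense set. The second kind concerns all potentials. Filonov and Kachkovskiy \cite{FK18} proved that, for $d=2$, every global extremum of a band function is attained on a finite set. They point out that their method is specific to the plane and leave higher dimensions open. For discrete operators on $\Z^d$ with suitable periods, the extremal sets have dimension at most $d-2$ \cite{Liu,FK24}, a bound which still allows curves when $d=3$.

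Our first goal is to solve the three-dimensional problem for media with a centre of inversion. This is the symmetry of silicon, germanium and rock salt, among many other crystals. We prove that, for every smooth, real and even periodic potential on $\R^3$, each gap edge is attained at finitely many quasi-momenta. Our second goal is to describe the other critical points of the band functions, including those which lie inside the spectrum. The symmetry is used in an essential way. We do not settle the problem for potentials without a centre of inversion, nor in dimension $d\geq4$.

Both goals are reached by studying the bilinear current $\int f(-x)\nabla f(x)\,dx$ of a Bloch wave $f$. In honeycomb media, this integral gives the slope of the Dirac cones \cite{FW,DF}, and Delourme and Fliss \cite{DF} prove that it does not vanish in thin domains by computing it on a one-dimensional limit problem. We also prove a non-vanishing property through one-dimensional limit problems, the large parameter being here the imaginary part of the quasi-momentum. Since the current contains no complex conjugation, a curve of extrema extends to a complex curve of waves with zero current, and such a curve must go to infinity. We show that, near infinity, the quasi-momenta of these waves are confined to sets of very small total diameter. The use of large complex quasi-momenta goes back to Thomas \cite{Thomas}, and is also central in \cite{FK18}. The fact that directional Hill operators describe complex Bloch and Fermi varieties at infinity is due to Kn\"orrer and Trubowitz \cite{KT} and to B\"attig, Kn\"orrer and Trubowitz \cite{BKT}. The difficulty here is that we cannot choose the direction in which the curve escapes, so that every configuration of resonances has to be handled.

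Section~\ref{sec:model} introduces the operator and states the results. In Section~\ref{sec:current}, we reduce them to an estimate at large imaginary quasi-momentum, which is proved in Section~\ref{sec:asym}. The appendices contain a quantitative result on the limit operators and two technical lemmas.

\section{Model problem}\label{sec:model}

\subsection{The periodic medium}

Let $\Lambda$ be a lattice of $\R^3$, let $\Lambda^*=\{c\in\R^3,\ c\cdot\Lambda\subset2\pi\Z\}$ be its dual lattice, and let $\cB=\R^3/\Lambda^*$. After a dilation, we may suppose that $|c|\geq1$ for all $c\in\Lambda^*\setminus\{0\}$. The points of $\Lambda^*$ are called \emph{modes}. In the whole paper, the potential satisfies
\begin{equation}\label{eq:hyp}
V\in C^\infty(\R^3/\Lambda;\R),\qquad V(-x)=V(x).
\end{equation}
A centre of inversion located elsewhere is brought to the origin by a translation. On $\C^3$, the products $p\cdot p'$ and $p\times p'$ are \emph{bilinear}, while $|p|$ is the Hermitian norm.

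\subsection{Mathematical formulation}

Let $H=-\Delta+V$ in $L^2(\R^3)$. For $k\in\R^3$, we denote by $\lambda_1(k)\leq\lambda_2(k)\leq\dots$ the eigenvalues of $H(k)=(-i\nabla+k)^2+V$ in $L^2(\R^3/\Lambda)$. The band functions $\lambda_j$ are continuous on $\cB$, and $\sigma(H)$ is the union of their ranges. The Fermi surface at the energy $\lambda\in\R$ is
\[
\mathcal F_\lambda:=\{k\in\cB,\ \lambda\in\sigma(H(k))\}.
\]

Let us fix $\lambda\in\R$ and write $V-\lambda=\sum_{c\in\Lambda^*}v_ce^{ic\cdot x}$. By \eqref{eq:hyp}, the sequence $(v_c)$ is real, even and rapidly decreasing. In the Fourier basis, $H(k)-\lambda$ becomes the operator $A(k)$ of $\ell^2(\Lambda^*)$ given by
\begin{equation}\label{eq:A}
A(k)=\diag(q_c(k))+\cV,\quad q_c(k)=(k+c)\cdot(k+c),\quad(\cV u)_c=\sum_{c'}v_{c-c'}u_{c'}.
\end{equation}
This formula defines $A(k)$ for all $k\in\C^3$, on the domain $\{u,\ \sum|c|^4|u_c|^2<\infty\}$. Its matrix is symmetric, and it is real when $k$ is real.

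\begin{definition}[The current]
For $k\in\C^3$ and $u$ in the domain of $A(k)$, we set
\[
J(k,u):=\sum_{c\in\Lambda^*}u_c^2\,(k+c)\in\C^3.
\]
We denote by $\cZ_\lambda$ the set of the $k\in\C^3$ for which there exists $u\neq0$ such that $A(k)u=0$ and $J(k,u)=0$.
\end{definition}

If $f(x)=\sum u_ce^{i(k+c)\cdot x}$, then $J(k,u)$ is the mean value of $-i f(-x)\nabla f(x)$. The set $\cZ_\lambda$ is $\Lambda^*$-periodic.

\subsection{Main results}

Our first result concerns the edges of the spectrum.

\begin{theorem}[Gap edges]\label{th:edges}
Assume \eqref{eq:hyp}. For every $\lambda\in\partial\sigma(H)$, the set $\mathcal F_\lambda$ is finite.
\end{theorem}

For a periodic elliptic equation with smooth coefficients, the solutions with a given polynomial growth form a finite-dimensional space if and only if the real Fermi surface is finite \cite{KP01,KP07}. We thus obtain a Liouville theorem.

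\begin{corollary}
Assume \eqref{eq:hyp}. For every $\lambda\in\partial\sigma(H)$ and every $n\geq0$, the solutions of $(-\Delta+V)f=\lambda f$ in $\R^3$ such that $f(x)=O((1+|x|)^n)$ form a finite-dimensional space.
\end{corollary}

The next result does not require a gap.

\begin{theorem}[Arbitrary bands]\label{th:bands}
Assume \eqref{eq:hyp} and let $j\geq1$.
\begin{enumerate}[(i)]
\item If $\lambda_j(k)$ is a simple eigenvalue of $H(k)$ and $\nabla\lambda_j(k)=0$, then $k$ is an isolated critical point of $\lambda_j$.
\item Let $\lambda\in\R$. All but finitely many of the points $k\in\cB$ where $\lambda_j$ has a local minimum equal to $\lambda$ are conical contacts, in the following sense. The eigenvalue $\lambda=\lambda_{j-1}(k)=\lambda_j(k)$ is exactly double, and there exist a unit vector $e$ and $\gamma,C>0$ such that, for small $\xi\in\R^3$,
\[
\min\big(\lambda_j(k+\xi)-\lambda,\ \lambda-\lambda_{j-1}(k+\xi)\big)\geq\gamma|\xi\times e|-C|\xi|^2.
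\]
The same holds for local maxima, with the pair $(\lambda_j,\lambda_{j+1})$.
\end{enumerate}
\end{theorem}

Both theorems are consequences of the following one.

\begin{theorem}[Waves with zero current]\label{th:discrete}
Assume \eqref{eq:hyp}. For every $\lambda\in\R$, the set $\cZ_\lambda$ has no accumulation point in $\C^3$.
\end{theorem}

\begin{remark}
Theorem~\ref{th:edges} extends to the operators $w^{-1}(-\operatorname{div}a\nabla+V)$ in $L^2(w\,dx)$, where $a,w>0$ and $V$ satisfy \eqref{eq:hyp}. Indeed, the substitution $f\mapsto\sqrt a f$ turns the form $\int a|\nabla f|^2+(V-\lambda w)|f|^2$ into the form of $-\Delta+\widetilde V$, with $\widetilde V=\Delta\sqrt a/\sqrt a+(V-\lambda w)/a$. At each $k$, it preserves the index and the nullity. An edge $\lambda$ of the first operator thus gives an edge $0$ of the second one, with the same Fermi surface.
\end{remark}

\begin{remark}
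Theorem~\ref{th:discrete} is false in dimension four. Let $W$ be an even Hill potential with an open gap, let $\mu$ be the critical point of the discriminant in this gap, and let $f$ be a Bloch solution at the energy $\mu$. The quasi-momentum is stationary at $\mu$, and differentiating the equation shows that $f(-s)f(s)$ has mean zero. For $V=W(x_1)+W(x_2)$, the waves $f(x_1)f(x_2)e^{i(k_3x_3+k_4x_4)}$ with $k_3^2+k_4^2=\lambda-2\mu$ then have zero current. Their quasi-momenta are not real, so this example does not contradict a four-dimensional version of Theorem~\ref{th:edges}.
\end{remark}

\section{Bloch waves with zero current (proof of the main theorems)}\label{sec:current}

From now on, $\lambda$ is fixed, and $C$ denotes constants which depend only on $\Lambda$, $V$ and $\lambda$. We set
\[
m_0:=\sum_c|v_c|\geq\|\cV\|,\qquad M:=4(m_0+1).
\]

\subsection{Schur complement reduction}\label{sec:schur}

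We shall use several times the following classical reduction. Let $X\subset\Lambda^*$ and let $T=\diag(a_c)+\cV_X$ in $\ell^2(X)$, where $\cV_X$ is the compression of $\cV$. Let $S\subset X$ be a finite set such that $|a_c|\geq M$ on $X\setminus S$. By a Neumann series, the compression $T'$ of $T$ to $X\setminus S$ is invertible, with
\begin{equation}\label{eq:inverse}
\|T'^{-1}\|\leq(M-m_0)^{-1},\qquad\|\diag(a_c)\,T'^{-1}\|\leq2.
\end{equation}
For $z\in\C^S$, we set $Uz:=z-T'^{-1}\big((\cV_Xz)|_{X\setminus S}\big)$. The vector $\sM z:=TUz$ is supported in $S$, and the matrix $\sM$ is the Schur complement of $T$ on $S$. If $z=u|_S$, then $u-Uz=T'^{-1}\big((Tu)|_{X\setminus S}\big)$. Hence
\begin{equation}\label{eq:schur}
\|z\|\leq\|Uz\|\leq2\|z\|,\qquad\|u-Uz\|\leq\|Tu\|,\qquad\|\sM z\|\leq2\|Tu\|.
\end{equation}
In particular, $\ker T=U\ker\sM$.

\begin{lemma}\label{lem:analytic}
The set $\cZ_\lambda$ is a closed complex analytic subset of $\C^3$.
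\end{lemma}

\begin{proof}
Near a given point, we apply the reduction to $A(k)$, with a set $S$ independent of $k$. Then $\sM(k)$ is holomorphic, and so is $U(k)$, with values in the domain of $A(k)$. The equations $\sM(k)z=0$ and $J(k,U(k)z)=0$ are holomorphic, and homogeneous in $z$. They define an analytic set of pairs $(k,[z])$, with $[z]$ in the projective space of $\C^S$. Its projection is $\cZ_\lambda$, which is therefore analytic by Remmert's proper mapping theorem \cite{Chirka}.
\end{proof}

\subsection{Proof of Theorem \ref{th:discrete}}

For a bounded set $E\subset\C^3$, we denote by $\len(E)$ the infimum of $\sum_i\operatorname{diam}E_i$ over the finite coverings $(E_i)$ of $E$. The main estimate of the paper, proved in Section~\ref{sec:asym}, is the following.

\begin{proposition}\label{prop:main}
Let $B$ be the closed unit ball of $\C^3$ centred at $k^0$. Then $\len(\cZ_\lambda\cap B)$ tends to $0$ as $|\im k^0|\to\infty$.
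\end{proposition}

Let us deduce Theorem~\ref{th:discrete}. Suppose that the set $\cZ'$ of the non-isolated points of $\cZ_\lambda$ is not empty. It is closed and periodic. By Lemma~\ref{lem:analytic}, it is the union of the irreducible components of $\cZ_\lambda$ of positive dimension.

We claim that $\im k$ is unbounded on $\cZ'$. Otherwise, $|\im k|$ attains its maximum over $\cZ'$ at some $k_*$. Let $Y$ be a component containing $k_*$. The maximum principle on $Y$, applied to $\exp(-ik\cdot\im k_*)$, gives $\im k\cdot\im k_*=|\im k_*|^2$ on $Y$. Since $|\im k|\leq|\im k_*|$, it follows that $\im k$ is constant on $Y$. Then $k$ is constant on $Y$, which is absurd.

We may thus choose $k^0\in\cZ'$ with $|\im k^0|$ arbitrarily large. A component containing $k^0$ is connected. It is also unbounded, because compact analytic subsets of $\C^3$ are finite. Hence $|k-k^0|$ takes all the values of $[0,1]$ on $\cZ_\lambda\cap B$. This gives $\len(\cZ_\lambda\cap B)\geq1$ and contradicts Proposition~\ref{prop:main}.\qed

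\subsection{Proof of Theorems \ref{th:edges} and \ref{th:bands}}

By Theorem~\ref{th:discrete}, the real points of $\cZ_\lambda$ form a finite subset of $\cB$. Let $k\in\mathcal F_\lambda$. Since $A(k)$ is real, its kernel is the complexification of a real space $K$, of dimension $h\geq1$. For $\xi\in\R^3$, we denote by $J_\xi$ the real quadratic form $u\mapsto2\xi\cdot J(k,u)$ on $K$. By first order perturbation theory \cite{Kato}, the $h$ eigenvalues of $A(k+\xi)$ close to $0$ are the eigenvalues of $J_\xi$, up to $O(|\xi|^2)$. Since $J_{-\xi}=-J_\xi$, we obtain the following property.
\begin{itemize}
\item[(P)] If these $h$ eigenvalues are nonnegative for all small $\xi$, or nonpositive for all small $\xi$, then all the forms $J_\xi$ vanish, and $k\in\cZ_\lambda$.
\end{itemize}
If $\lambda\in\partial\sigma(H)$, then (P) applies at every $k\in\mathcal F_\lambda$. This proves Theorem~\ref{th:edges}.

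In the situation of Theorem~\ref{th:bands}(i), $\lambda_j$ is real analytic near $k$. By the \L ojasiewicz gradient inequality \cite{BM}, all its critical points close to $k$ have the same critical value $\lambda$. They all belong to $\cZ_\lambda$, which proves (i).

We prove (ii) for minima, the case of maxima being symmetric. The sets $\{k\in\cB,\ \dim\ker A(k)\geq h\}$ are real analytic, since they are locally defined by minors of $\sM(k)$, and they are empty for large $h$. The sets $D_h=\{k\in\cB,\ \dim\ker A(k)=h\}$ are thus semianalytic in a compact manifold, and have finitely many isolated points \cite{BM}. We discard these points and those of $\cZ_\lambda$.

Let $k\in D_h$ be one of the remaining local minima, and let $e$ be a limit of directions from $k$ to nearby points of $D_h$. Then $J_e=0$. Let $(\xi,\xi')$ be any basis of $e^\perp$. As $k\notin\cZ_\lambda$, the forms $J_\xi$ and $J_{\xi'}$ have no common nontrivial complex zero, which forces $h\leq2$. By (P), $\lambda_j$ is not the lowest of the $h$ bands. Hence $h=2$ and $\lambda_{j-1}(k)=\lambda_j(k)$. The largest eigenvalue of each form $J_\zeta$, $\zeta\in\R^3$, is nonnegative. Applying this to $\pm\zeta$, we get $\det J_\zeta\leq0$.

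Suppose that $\det J_\xi=0$, so that $J_\xi=az_1^2$ in suitable coordinates $(z_1,z_2)$. We have $a\neq0$, since $J_{\xi'}$ has a nontrivial complex zero. If $a'$ is the coefficient of $z_2^2$ in $J_{\xi'}$, then $0\geq\det J_{\xi+s\xi'}=saa'+O(s^2)$, so that $a'=0$. Then $(0,1)$ is a common zero, which is excluded. Therefore $\det J_\xi<0$ for all $\xi\in e^\perp\setminus\{0\}$, and (ii) follows by homogeneity.\qed

\section{Asymptotic analysis at large imaginary quasi-momentum}\label{sec:asym}

We say that a mode $c$ is \emph{resonant} at $k$ if $|q_c(k)|\leq M$. When $|\im k|$ is large, the resonant modes lie close to a circle of radius $|\im k|$, and a Bloch wave splits into packets located near them. We first study the limit operators, which describe one packet. We then prove Proposition~\ref{prop:main} by distinguishing three cases: one packet, two packets, and three packets or more. For any sequence $u$, we write $N(u):=\sum_cu_c^2$. We shall often use the identity
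\begin{equation}\label{eq:identity}
2(k+r)\cdot n=q_{r+n}(k)-q_r(k)-|n|^2,\qquad r,n\in\Lambda^*.
\end{equation}

\subsection{The limit operators}

Let $b\in\Lambda^*\setminus\{0\}$ and $\Theta_b:=\{t\in\R,\ tb\in\Lambda^*\}$. If $\alpha=q_r(k)$ and $\beta=q_{r+b}(k)$, then by \eqref{eq:identity},
\[
q_{r+tb}(k)=a_t(\alpha,\beta):=(1-t)\alpha+t\beta+t(t-1)|b|^2.
\]
The compression of $A(k)$ to the line $r+\R b$ is therefore the operator of $\ell^2(\Theta_b)$ given by
\[
(\cH_b(\alpha,\beta)w)_t=a_t(\alpha,\beta)\,w_t+\sum_{t'\in\Theta_b}v_{(t-t')b}\,w_{t'}.
\]
We set $I(w):=\sum_t t\,w_t^2$. The next proposition is the place where the limit problem uses that $V$ is real and even.

\begin{proposition}\label{prop:hill}
\begin{enumerate}[(i)]
\item Let $(\alpha,\beta)\in\C^2$. The kernel of $\cH_b(\alpha,\beta)$ has dimension at most $2$, and it contains no $w\neq0$ such that $N(w)=I(w)=0$.
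\item There exists $\eta_0>0$, independent of $b$, such that for $|\alpha|,|\beta|\leq M$ and $1/2\leq\|w\|\leq1$,
\[
\|\cH_b(\alpha,\beta)w\|+|N(w)|+|I(w)|\geq\eta_0.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Define $\kappa$ and $\mu$ by $2\kappa|b|=\beta-\alpha-|b|^2$ and $\mu=\kappa^2-\alpha$, so that $a_t=(\kappa+t|b|)^2-\mu$. If $w$ is in the kernel, then $f(s)=\sum_tw_te^{i(\kappa+t|b|)s}$ solves the Hill equation
\[
-f''+Wf=\mu f,\qquad W(s)=\sum_{t\in\Theta_b}v_{tb}\,e^{it|b|s}.
\]
This gives the bound on the dimension. The potential $W$ is real, even and $P$-periodic, where $2\pi/P$ generates $|b|\Theta_b$. Thus $\check f(s)=f(-s)$ solves the same equation. The mean value of $\check ff$ is $N(w)$, and the constant Wronskian $\check ff'-\check f'f$ is equal to $2i(\kappa N(w)+|b|I(w))$.

Suppose that $w\neq0$ and $N(w)=I(w)=0$. The Wronskian vanishes, so that $\check f=\pm f$. Comparing the Floquet multipliers of $f$ and $\check f$, we get $e^{i\kappa P}=\pm1$. Hence $\mu$ is a periodic or antiperiodic eigenvalue, and it is real. Being even or odd, $f$ is then a multiple of a real solution. The mean value of $\check ff=\pm f^2$ cannot vanish, which is a contradiction.

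(ii) For $t\in\Theta_b\setminus\{0,1\}$, we have $|tb|\geq1$ and $|(t-1)b|\geq1$. With $s_t=\max(|t|,|t-1|)\geq1/2$, this gives $|t(t-1)||b|^2\geq s_t|b|$, and
\begin{equation}\label{eq:largeb}
|a_t(\alpha,\beta)|\geq s_t|b|/2\qquad\text{if }t\neq0,1,\quad|b|\geq8M,\quad|\alpha|,|\beta|\leq2M.
\end{equation}
Suppose that the three quantities in (ii) tend to $0$ along a sequence $(b,\alpha,\beta,w)$. Then $\sum_t|a_tw_t|^2$ is bounded. If $b$ is constant along a subsequence, $\sum_t t^4|w_t|^2$ is bounded, and by compactness we obtain a limit which contradicts (i). If $|b|\to\infty$, then \eqref{eq:largeb} gives $\sum_{t\neq0,1}s_t^2|w_t|^2\to0$. Hence $N(w)=w_0^2+w_1^2+o(1)$ and $I(w)=w_1^2+o(1)$. This implies $\|w\|\to0$, which is again a contradiction.
\end{proof}

The quantity $N(w)$ alone may vanish, but only for isolated values of $(\alpha,\beta)$. We need a quantitative form of this fact, which is proved in Appendix~\ref{app:branch}.

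\begin{proposition}\label{prop:branch}
There exist an integer $\nu\geq1$ and a constant $C$ with the following property. For all $b$ and all $\eta\in(0,1)$, the set of the $(\alpha,\beta)$ such that $|\alpha|,|\beta|\leq M$ and
\[
\|\cH_b(\alpha,\beta)w\|+|N(w)|\leq\eta\quad\text{for some $w$ with }1/2\leq\|w\|\leq1
\]
can be covered by $\nu$ sets of diameter at most $C\eta^{1/\nu}$.
\end{proposition}

\subsection{Decomposition of a Bloch wave into packets}

In the rest of this section, $\tau:=|\im k^0|$ is large and $k\in B$. A quantity is called \emph{negligible} if it is $O(\tau^{-n})$ for every $n$. All the estimates are uniform with respect to $k^0$ and $k$.

Let $g=\sum_{j\geq0}(|v|/M)^{*j}$, where $*$ is the convolution on $\Lambda^*$. This nonnegative sequence is rapidly decreasing, because it is the sequence of the Fourier coefficients of the smooth function $(1-M^{-1}\sum|v_c|e^{ic\cdot x})^{-1}$. We fix a length $\rho=\rho(\tau)$ and a negligible $\varepsilon=\varepsilon(\tau)>0$ such that
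\begin{equation}\label{eq:scales}
\rho\to\infty,\qquad\rho=\tau^{o(1)},\qquad\sum_{|c|\geq\rho}(g_c+|v_c|)\leq\varepsilon^2.
\end{equation}
To do so, we choose an increasing sequence $\tau_j\geq j^j$ such that the sum over $|c|\geq\tau^{1/j}$ is at most $\tau^{-2j}$ for $\tau\geq\tau_j$. We then take $\rho=\tau^{1/j}$ and $\varepsilon=\tau^{-j}$ for $\tau\in[\tau_j,\tau_{j+1})$.

The second point of the next lemma is a variant of Jarn\'ik's observation that three lattice points cannot lie on a short arc of a large circle \cite{Jarnik}.

\begin{lemma}\label{lem:modes}
Let $r$ be resonant at $k\in B$.
\begin{enumerate}[(i)]
\item We have $\tau/2\leq|k+r|\leq2\tau$. In particular, only $O(\tau^3)$ modes are resonant at some point of $B$.
\item The modes $c$ such that $|c-r|\leq\rho^{10}$ and $|q_c(k)|\leq\tau^{1/2}$ lie on one line through $r$. For $R\leq\tau^{1/2}$, at most $4\sqrt R+2$ of them satisfy $|q_c(k)|\leq R$.
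\end{enumerate}
\end{lemma}

\begin{proof}
Point (i) follows from $|k+c|^2=2|\im k|^2+\re q_c(k)$. Suppose that $r+b$ and $r+n$ are two modes as in (ii), with $b\times n\neq0$. Then $|b\times n|\geq1/C$, because $b\times n$ belongs to a fixed lattice. By \eqref{eq:identity} and Lemma~\ref{lem:gram}(i), we get $|k+r|\leq C\rho^{10}\tau^{1/2}$, which contradicts (i). Finally, the modes of the line are the $r+jn$, $j\in\Z$, for some $n\neq0$, and $q_{r+jn}(k)=|n|^2(j-j_1)(j-j_2)$ with $j_1,j_2\in\C$. If this number has modulus at most $R$, then $j$ is within $\sqrt R$ of $j_1$ or $j_2$.
\end{proof}

Let $\psi$ be a unit vector of $\ker A(k)$. We say that a mode $r$ is \emph{active} if it is resonant and $|\psi_r|\geq\varepsilon$.

\begin{lemma}\label{lem:local}
\begin{enumerate}[(i)]
\item The restriction of $\psi$ to the modes at distance at least $\rho$ from every active mode has negligible norm. In particular, there is an active mode.
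\item For each active mode $r$, there is a unit vector $u$, supported in $\{|c-r|\leq\rho^2\}$, such that $\|A(k)u\|\leq\tau^4\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $c$ is not resonant, the equation gives $|\psi_c|\leq M^{-1}(|v|*|\psi|)_c$. Iterating this inequality, we obtain
\begin{equation}\label{eq:decay}
|\psi_c|\leq\sum_{r\text{ resonant}}g_{c-r}\,|\psi_r|,\qquad c\in\Lambda^*.
\end{equation}
In $\ell^2$ norm, the inactive modes $r$ contribute $O(\tau^3\varepsilon)$. On the set considered in (i), the active ones contribute $O(\tau^3\varepsilon^2)$. This proves (i).

By Lemma~\ref{lem:modes}, there are at most $4\sqrt M+2$ resonant modes within $\rho^{10}$ of $r$. We can thus choose $s\in[1,\rho^2]$ such that no resonant mode lies within $2\rho$ of the sphere $|c-r|=s$. Let $\chi$ be the indicator function of $\{|c-r|\leq s\}$. Then $A(k)\chi\psi=[\cV,\chi]\psi$. In this commutator, the entries with $|c-c'|\geq\rho$ contribute $O(\varepsilon^2)$. The others only involve the values of $\psi$ within $\rho$ of the sphere, whose norm is $O(\tau^3\varepsilon^2)$ by \eqref{eq:decay}. Since $\|\chi\psi\|\geq\varepsilon$, the vector $u=\chi\psi/\|\chi\psi\|$ satisfies (ii).
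\end{proof}

A packet for which $N$ is small is described by one of the limit operators.

\begin{lemma}\label{lem:packet}
Let $r$ be resonant at $k\in B$. Let $u$ be a unit vector supported in $\{|c-r|\leq\rho^{10}\}$, such that $\|A(k)u\|\leq\tau^{-1/2}$ and $|N(u)|\leq1/2$. Then the support of $u$ contains a resonant mode $r+b$ with $b\neq0$. The part of $u$ outside the line $r+\R b$ has norm $O(\tau^{-1/2})$, and $w=(u_{r+tb})_{t\in\Theta_b}$ satisfies
\[
\|\cH_b(q_r(k),q_{r+b}(k))w\|\leq C\tau^{-1/2},\qquad|N(w)-N(u)|\leq C\tau^{-1}.
\]
\end{lemma}

\begin{proof}
We have $\|\diag(q_c(k))u\|\leq m_0+1=M/4$. The sum of $|u_c|^2$ over the non-resonant modes is thus at most $1/16$. If the support contained no resonant mode other than $r$, we would get $|N(u)|\geq7/8$. This proves the existence of $b$. By Lemma~\ref{lem:modes}, $|q_c(k)|>\tau^{1/2}$ at the modes of the support which are outside the line. This bounds the corresponding part of $u$, and the last two estimates follow.
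\end{proof}

For each $k\in\cZ_\lambda\cap B$, we now choose a unit vector $\psi\in\ker A(k)$ such that $J(k,\psi)=0$, and a maximal family $r_1,r_2,\dots$ of active modes at mutual distances at least $\rho^3$. Every active mode is within $\rho^3$ of this family. There are three possibilities.

\medskip
{\bf Case 1.} The family has one element, or it has two and $|r_1-r_2|\leq\rho^9$. We denote by $u_1$ the restriction of $\psi$ to $\{|c-r_1|\leq\rho^{10}\}$.

{\bf Case 2.} The family has two elements and $|r_1-r_2|>\rho^9$. For $i=1,2$, we denote by $u_i$ the restriction of $\psi$ to $\{|c-r_i|\leq\rho^4\}$.

{\bf Case 3.} The family has at least three elements.
\medskip

\noindent In Cases 1 and 2, $\psi-\sum_iu_i$ is negligible by Lemma~\ref{lem:local}(i). So is $A(k)u_i$, by the commutator argument used above, because $\psi$ is negligible within $\rho$ of the boundary of the balls. Moreover,
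\[
\sum_c|k+c|^2|\psi_c|^2\leq2|\im k|^2+m_0.
\]
By the Cauchy--Schwarz inequality, the current of $\psi-\sum_iu_i$ is negligible. With
\[
p_i:=k+r_i,\qquad\mg_i:=\sum_c(u_i)_c^2\,(c-r_i),
\]
the condition $J(k,\psi)=0$ thus implies that
\begin{equation}\label{eq:balance}
\sum_i\big(N(u_i)\,p_i+\mg_i\big)\quad\text{is negligible.}
\end{equation}
We show below that Case 1 does not occur, and that the points $k$ of each of the two other cases form a set whose $\len$ tends to $0$. This will prove Proposition~\ref{prop:main}.

\subsection{Proof of Proposition \ref{prop:main} -- Case 1}

Since $|\mg_1|\leq\rho^{10}$ and $|p_1|\geq\tau/2$, \eqref{eq:balance} gives $|N(u_1)|\leq C\rho^{10}/\tau$. We apply Lemma~\ref{lem:packet} to $u_1/\|u_1\|$, which provides $b$ and $w$. We have
\[
\mg_1=\|u_1\|^2I(w)\,b+O(\rho^{10}/\tau),\qquad|p_1\cdot b|\leq C\rho^{20},
\]
the second estimate coming from \eqref{eq:identity}. Taking the product of \eqref{eq:balance} with $b$, we obtain $|I(w)|\leq C\rho^{30}/\tau$. The three quantities of Proposition~\ref{prop:hill}(ii) then tend to $0$. Hence Case 1 is impossible for large $\tau$.

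\subsection{Proof of Proposition \ref{prop:main} -- Case 2}

We set $\ell:=\rho^4$ and $d:=|r_1-r_2|$, so that $d>\rho\,\ell^2$. We number the packets so that $\|u_2\|\geq\|u_1\|$. Then $\|u_2\|^2\geq1/3$.

\paragraph{Step 1. Each packet contains two resonant modes.}
By \eqref{eq:identity}, we have $|p_i\cdot(c-r_i)|\leq|q_c(k)|+M+\ell^2$ on the support of $u_i$. Besides, $\|\diag(q_c(k))u_i\|\leq m_0\|u_i\|+\|A(k)u_i\|$. Hence, up to a negligible term,
\begin{equation}\label{eq:moment}
\sum_c|(u_i)_c|^2\,|p_i\cdot(c-r_i)|\leq C\ell^2\|u_i\|^2.
\end{equation}
It follows that $|\mg_i\cdot p_j|\leq C\ell d$ for $i,j\in\{1,2\}$. We also have $|p_i\cdot p_i|\leq M$ and $p_1\cdot p_2=-d^2/2+O(1)$. Taking the products of \eqref{eq:balance} with $p_1$ and with $p_2$, we get
\begin{equation}\label{eq:Nsmall}
|N(u_1)|+|N(u_2)|\leq C\ell/d.
\end{equation}
Lemma~\ref{lem:packet} thus applies to $u_2/\|u_2\|$. It provides a vector $b_2$, with $|b_2|\leq\ell$, and a sequence $w$. By Proposition~\ref{prop:hill}(ii), $|I(w)|\geq\eta_0/2$.

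We now take the product of \eqref{eq:balance} with $p_1\times p_2$. With $D(n):=\det(p_1,p_2,n)$, we find that $D(\mg_1)+D(\mg_2)$ is negligible. By Lemma~\ref{lem:gram}(ii) and \eqref{eq:moment},
\[
|D(\mg_1)|\leq C\ell d^2\|u_1\|^2+o(1).
\]
By the same lemma, the modes outside the line $r_2+\R b_2$ contribute to $D(\mg_2)$ at most
\[
Cd\sum_{c\notin r_2+\R b_2}|(u_2)_c|^2\big(|q_c(k)|+\ell d\big)\leq Cd\big(\tau^{-1/2}+\ell d/\tau\big)=o(d^2).
\]
The modes of the line contribute $\|u_2\|^2I(w)D(b_2)$, whose modulus is at least $d^2/C$ by Lemma~\ref{lem:gram}(iii). We conclude that $\|u_1\|^2\geq1/(C\ell)$. By \eqref{eq:Nsmall},
\[
|N(u_1)|/\|u_1\|^2\leq C\ell^2/d\leq C/\rho.
\]
Lemma~\ref{lem:packet} therefore also applies to $u_1/\|u_1\|$, and gives a resonant mode $r_1+b_1$ with $0<|b_1|\leq\ell$.

\paragraph{Step 2. The two packets are far apart.}
Let us show that
\begin{equation}\label{eq:far}
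d\geq\tau/(C\ell^2).
\end{equation}
By \eqref{eq:identity}, $|p_i\cdot b_i|\leq C|b_i|^2$. If $b_1\times b_2\neq0$, then $|p_1\cdot b_2|\leq C\ell d$, and Lemma~\ref{lem:gram}(i) applied to $(p_1,b_1,b_2)$ gives $\tau\leq C\ell^2d$. Otherwise, let $e=b_1/|b_1|$. Then $|p_i\cdot e|\leq C\ell$ for $i=1,2$. Hence $|(r_2-r_1)\cdot e|\leq C\ell$ and $|(r_2-r_1)\times e|\geq d/2$. Since $|p_1\cdot(r_2-r_1)|\leq Cd^2$, the same lemma applied to $(p_1,e,r_2-r_1)$ gives $\tau\leq Cd$. This proves \eqref{eq:far}.

By \eqref{eq:Nsmall} and \eqref{eq:far}, $|N(w)|\leq C\ell^3/\tau$. Consequently, $(q_{r_2}(k),q_{r_2+b_2}(k))$ belongs to the set of Proposition~\ref{prop:branch}, with $b=b_2$ and $\eta=C\tau^{-1/2}$.

\paragraph{Step 3. Counting the configurations.}
Fix $b\in\Lambda^*$ with $0<|b|\leq\ell$, and set $e=b/|b|$ and $\theta=\im k^0/\tau$. Suppose that $r$ and $r+b$ are both resonant at some $k\in B$, and let $\xi=\re k^0+r$. The real and imaginary parts of the relations $q_r(k)=O(1)$ and $(k+r)\cdot e=O(\ell)$ give
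\[
|\xi|=\tau+O(1),\qquad\xi\cdot\theta=O(1),\qquad\xi\cdot e=O(\ell),\qquad\theta\cdot e=O(\ell/\tau).
\]
Thus $\xi$ is within $O(\ell)$ of one of the two vectors of length $\tau$ orthogonal to $\theta$ and $e$. There are $O(\ell^3)$ choices of $b$, and $O(\ell^3)$ choices of $r$ for each of them. As $k$ varies in $B$, only $O(\ell^{12})$ quadruples $(r_1,b_1,r_2,b_2)$ occur.

\paragraph{Step 4. Conclusion.}
We sort the points $k$ of Case 2 according to this quadruple, and according to which of the $\nu$ sets of Proposition~\ref{prop:branch} contains $(q_{r_2}(k),q_{r_2+b_2}(k))$. Let $k$ and $k+\delta$ be in the same class. Since $q_{r_2+b_2}-q_{r_2}$ is affine with gradient $2b_2$, we have $|\delta\cdot b_2|\leq C\tau^{-1/(2\nu)}$. Since $|\delta|\leq2$, we also have
\[
2p_i\cdot\delta=q_{r_i}(k+\delta)-q_{r_i}(k)-\delta\cdot\delta=O(1).
\]
Cramer's formula reads
\[
D(b_2)\,\delta=(\delta\cdot p_1)\,p_2\times b_2+(\delta\cdot p_2)\,b_2\times p_1+(\delta\cdot b_2)\,p_1\times p_2.
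\]
Here $|D(b_2)|\geq|b_2|d^2/4$ and $|p_1\times p_2|=|p_1\times(r_2-r_1)|\leq C\tau d$. With \eqref{eq:far}, we obtain
\[
|\delta|\leq C\Big(\frac{\tau}{d^2}+\frac{\tau}{d}\,\tau^{-1/(2\nu)}\Big)\leq C\ell^4\tau^{-1/(2\nu)}.
\]
The sum of the diameters of the classes is $O(\ell^{16}\tau^{-1/(2\nu)})$. It tends to $0$, because $\ell=\tau^{o(1)}$.

\subsection{Proof of Proposition \ref{prop:main} -- Case 3}

The current plays no role in this case. Fix three modes $r_1,r_2,r_3$ with $d_{ij}:=|r_i-r_j|\geq\rho^3$, and let $X_i=\{c\in\Lambda^*,\ |c-r_i|\leq\rho^2\}$. Let $E$ be the set of the $k\in B$ such that, for each $i$, the mode $r_i$ is resonant and there is a unit vector $u$ supported in $X_i$ with $\|A(k)u\|\leq\tau^4\varepsilon$. By Lemmas~\ref{lem:modes} and~\ref{lem:local}, the points of Case 3 are covered by $O(\tau^9)$ such sets. It is thus enough to prove that $\len(E)$ is negligible, uniformly with respect to the triple.

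Suppose that this is false. There are then an integer $n_0$ and a sequence of points $k^0$ and of triples such that $\tau\to\infty$ and
\begin{equation}\label{eq:absurd}
\len(E)\geq\tau^{-n_0}.
\end{equation}
We work along this sequence, and fix a constant $R\geq2M+4$ such that $(8\sqrt R+2)M^2<R^2$.

\paragraph{Step 1. Coordinates adapted to the three packets.}
Choose $k^1\in E$, and set
\[
p_i=k^1+r_i,\qquad\delta=k-k^1,\qquad y_i=2p_i\cdot\delta.
\]
By Lemma~\ref{lem:gram}(iv), $y=(y_1,y_2,y_3)$ is a system of affine coordinates on $\C^3$, and $|\delta|\leq C\tau^2|y|$. On $E$, we have $|y_i|=|q_{r_i}(k)-q_{r_i}(k^1)-\delta\cdot\delta|\leq R$. We claim that, uniformly on the polydisc $\Omega=\{|y_j|<2R,\ j=1,2,3\}$,
\begin{equation}\label{eq:decouple}
q_c(k)=q_c(k^1)+y_i+o(1)\big(1+|q_c(k^1)|\big),\qquad c\in X_i.
\end{equation}

By symmetry, we may take $i=1$ and $d_{13}\geq d_{12}$. Write $n=c-r_1=\sum_j\gamma_jp_j$. Then
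\[
q_c(k)-q_c(k^1)=y_1+\sum_j\gamma_jy_j+\delta\cdot\delta.
\]
If $\Gamma$ is the matrix $(p_i\cdot p_j)$, then $4\,\delta\cdot\delta=y\cdot\Gamma^{-1}y=o(1)$ by Lemma~\ref{lem:gram}(iv). Next, $|p_1\cdot n|\leq|q_c(k^1)|+M+\rho^4$ and $d_{13}/(d_{12}d_{23})\leq2\rho^{-3}$. Lemma~\ref{lem:gram}(ii) and (iv) then give
\[
|\gamma_2|=\frac{|\det(p_1,n,p_3)|}{|\det(p_1,p_2,p_3)|}\leq C\,\frac{|p_1\cdot n|+\rho^2d_{13}}{d_{12}d_{23}}\leq\frac C\rho\big(1+|q_c(k^1)|\big).
\]
The same bound holds for $\gamma_3$. It also holds for $\gamma_1$, because
\[
\gamma_1\,p_1\cdot p_3=p_1\cdot n+(r_3-r_1)\cdot n-\gamma_2\,p_2\cdot p_3-\gamma_3\,p_3\cdot p_3,
\]
where $|p_1\cdot p_3|\geq d_{13}^2/4$ and $|p_2\cdot p_3|\leq Cd_{13}^2$. This proves \eqref{eq:decouple}.

\paragraph{Step 2. Three equations which decouple in the limit.}
Let $A_i(k)$ be the compression of $A(k)$ to $X_i$, and let $S_i=\{c\in X_i,\ |q_c(k^1)|\leq4R\}$. By Lemma~\ref{lem:modes}, $S_i$ has at most $8\sqrt R+2$ elements. For $c\in X_i\setminus S_i$ and $y\in\Omega$, both $q_c(k)$ and $q_c(k^1)+y_i$ have modulus at least $|q_c(k^1)|/4\geq M$. We can thus define the Schur complements on $S_i$
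\[
\sM_i(y)\ \text{ of }\ A_i(k),\qquad\sM_i^0(y_i)\ \text{ of }\ A_i(k^1)+y_i.
\]
These matrices have bounded size, and they are holomorphic and uniformly bounded on $\Omega$. By \eqref{eq:decouple}, the resolvent identity and \eqref{eq:inverse}, their difference tends to $0$ uniformly on $\Omega$. By Montel's theorem, we may extract a subsequence along which, locally uniformly,
\[
F_i(y):=\det\sM_i(y)\longrightarrow f_i(y_i),
\]
where $f_i$ is a holomorphic function of one variable.

Let us check that $f_i\not\equiv0$. By the choice of $R$, the discs of radius $M$ centred at the points $-q_c(k^1)$, $c\in S_i$, cannot cover the disc of radius $R$. Hence there is $\zeta$, with $|\zeta|\leq R$, such that $|q_c(k^1)+\zeta|\geq M$ for all $c\in X_i$. Then $\|(A_i(k^1)+\zeta)u\|\geq\|u\|$ for all $u$. Taking $u=Uz$, we get $\|\sM_i^0(\zeta)z\|\geq\|z\|$, so that $|\det\sM_i^0(\zeta)|\geq1$. It follows that $\max_{|\zeta|\leq R}|f_i(\zeta)|\geq1$. The limit map $y\mapsto(f_1(y_1),f_2(y_2),f_3(y_3))$ therefore has only isolated zeros.

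\paragraph{Step 3. Conclusion.}
Let $k\in E$. By \eqref{eq:schur}, there is for each $i$ a vector $z$ such that $\|z\|\geq1/3$ and $\|\sM_i(y)z\|\leq2\tau^4\varepsilon$. Hence $|F_i(y)|\leq C\tau^4\varepsilon$. We apply Lemma~\ref{lem:cover} to $(F_1,F_2,F_3)$ on the closed polydisc of radius $R$. It shows that $E$ is covered by a bounded number of sets whose diameter is negligible in the coordinates $y$, hence also in the coordinates $k$. This contradicts \eqref{eq:absurd} and ends the proof of Proposition~\ref{prop:main}.\qed

\appendix

\section{Proof of Proposition \ref{prop:branch}}\label{app:branch}

We may suppose that $\eta\leq1/4$. On the bidisc $|\alpha|,|\beta|<2M$, we apply the reduction of Section~\ref{sec:schur} to $\cH_b(\alpha,\beta)$. If $|b|\geq8M$, we take $S=\{0,1\}$, which is allowed by \eqref{eq:largeb}. For each of the finitely many other vectors $b$, we take a finite set $S\supset\{0,1\}$ outside which $|a_t|\geq M$ on the bidisc. For $t_0\in S$, we consider the map
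\[
G_{b,t_0}(\alpha,\beta,z)=\big(\sM(\alpha,\beta)z,\ N(U(\alpha,\beta)z)\big),\qquad z\in\C^S,\quad z_{t_0}=1.
\]
It is holomorphic from an open subset of $\C^{|S|+1}$ to $\C^{|S|+1}$.

Let $(\alpha,\beta,w)$ be as in the proposition. By \eqref{eq:schur}, $\|w|_S\|\geq1/8$. We divide $w|_S$ by one of its coordinates $w_{t_0}$ of largest modulus. By \eqref{eq:schur} again, we obtain a point $z$ of the closed unit polydisc such that $|G_{b,t_0}(\alpha,\beta,z)|\leq C\eta$. It thus remains to apply Lemma~\ref{lem:cover} to the maps $G_{b,t_0}$, uniformly in $b$.

As $|b|\to\infty$, we have $v_b\to0$, and $\|T'^{-1}\|\to0$ by \eqref{eq:largeb}. Hence $G_{b,t_0}$ converges locally uniformly to
\[
\big((\alpha+v_0)z_0,\ (\beta+v_0)z_1,\ z_0^2+z_1^2\big),
\]
which has two zeros with $z_{t_0}=1$. Lemma~\ref{lem:cover} gives the result for all but finitely many $b$.

For each remaining $b$, we apply the lemma to a constant sequence. We must check that the zeros of $G_{b,t_0}$ are isolated. If not, the zero set contains a nonconstant holomorphic disc $\sigma\mapsto(\alpha,\beta,z)$. Along it, $w=Uz$ satisfies $\cH_b(\alpha,\beta)w=0$ and $N(w)=0$. We differentiate the first relation and take the bilinear product with $w$. Since the matrix of $\cH_b$ is symmetric, we get
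\[
\alpha'N(w)+(\beta'-\alpha')I(w)=0.
\]
By Proposition~\ref{prop:hill}(i), $I(w)\neq0$, so that $\beta-\alpha$ is constant. Now $-\alpha$ is an eigenvalue of the fixed operator $\cH_b(0,\beta-\alpha)$, which has compact resolvent. Thus $\alpha$ is constant too. Therefore $w$ is nonconstant, satisfies $w_{t_0}=1$, and stays in a fixed kernel. This kernel has dimension $2$. The form $N$ vanishes on infinitely many of its lines, hence identically on it. But the quadratic form $I$ has a nontrivial zero in any complex plane, which contradicts Proposition~\ref{prop:hill}(i).\qed

\section{Technical results}\label{app:tech}

The first lemma is a \L ojasiewicz type inequality which is stable under perturbation.

\begin{lemma}\label{lem:cover}
Let $\Omega\subset\C^p$ be open and let $K\subset\Omega$ be compact. Let $G_n:\Omega\to\C^p$ be holomorphic maps which converge locally uniformly to a map $G$ having only isolated zeros. There exist $\nu\geq1$ and $C$, depending on $G$ and $K$, such that for $n$ large enough and for all $\eta>0$, the set $\{x\in K,\ |G_n(x)|\leq\eta\}$ can be covered by $\nu$ sets of diameter at most $C\eta^{1/\nu}$.
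\end{lemma}

\begin{proof}
We surround the finitely many zeros of $G$ in $K$ by open balls $B_j\Subset\Omega$ whose closures contain no other zero. Let $\sigma>0$ be such that $|G|\geq2\sigma$ on the spheres $\partial B_j$ and on $K\setminus\bigcup_jB_j$. For large $n$, we have $|G_n-G|<\sigma$ on these sets. The map $G_n$ is then proper from $B_j\cap\{|G_n|<\sigma\}$ to the ball $\{|\zeta|<\sigma\}$. It is therefore a finite branched covering, and by Rouch\'e's theorem its degree $\nu_j$ is the multiplicity of the zero of $G$ in $B_j$ (see \cite{Chirka}). For each coordinate $x_i$, the product
\[
P(t,\zeta)=\prod_{x\in B_j,\ G_n(x)=\zeta}(t-x_i),
\]
taken with multiplicities, is a monic polynomial of degree $\nu_j$ in $t$. Its coefficients are holomorphic in $\zeta$ and bounded independently of $n$.

Let $x\in K$ satisfy $|G_n(x)|\leq\eta\leq\sigma/2$. Then $x$ belongs to some $B_j$, and $P(x_i,G_n(x))=0$. Cauchy's estimates give $|P(x_i,0)|\leq C\eta$. Each coordinate of $x$ is thus within $(C\eta)^{1/\nu_j}$ of one of $\nu_j$ numbers. The result follows with $\nu=1+\sum_j\nu_j^p$. For $\eta>\sigma/2$, the covering by $K$ itself is suitable.
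\end{proof}

\begin{lemma}\label{lem:gram}
\begin{enumerate}[(i)]
\item If $p\in\C^3$ and if $b,n\in\R^3$ satisfy $b\times n\neq0$, then
\[
|p|\leq2\,\frac{|p\cdot b|\,|n|+|p\cdot n|\,|b|}{|b\times n|}+|p\cdot p|^{1/2}.
\]
\end{enumerate}
Moreover, there exist $C$ and $d_0$, depending only on $M$, with the following properties. Let the modes $r_i$ be resonant at $k\in\C^3$, let $p_i=k+r_i$, and suppose that $d_{ij}=|r_i-r_j|\geq d_0$ for $i\neq j$.
\begin{enumerate}[(i)]\setcounter{enumi}{1}
\item For all $n\in\R^3$, $|\det(p_1,p_2,n)|\leq Cd_{12}\big(|p_1\cdot n|+d_{12}|n|\big)$.
\item If $r_1+b$ is resonant and $0<|b|\leq d_{12}/d_0$, then $|\det(p_1,p_2,b)|\geq|b|\,d_{12}^2/4$.
\item We have $|\det(p_1,p_2,p_3)|\geq d_{12}d_{13}d_{23}/4$, and the entries of the inverse of $\Gamma=(p_i\cdot p_j)$ are bounded by $C/\min d_{ij}^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $p=p_\parallel+ae$, where $e$ is a real unit vector orthogonal to $b$ and $n$, and $p_\parallel\cdot e=0$. In the plane of $b$ and $n$, the vectors of the dual basis have lengths $|n|/|b\times n|$ and $|b|/|b\times n|$. This bounds $|p_\parallel|$, and we conclude with $a^2=p\cdot p-p_\parallel\cdot p_\parallel$.

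For the other points, we use that the square of a determinant is the determinant of the matrix of the bilinear products. Here $|\Gamma_{ii}|\leq M$ and $|\Gamma_{ij}+d_{ij}^2/2|\leq M$.

(ii) Let $d=d_{12}$, $t=p_1\cdot n$ and $t'=p_2\cdot n$, so that $|t'|\leq|t|+d|n|$. Then
\begin{align*}
\det(p_1,p_2,n)^2&=(\Gamma_{11}\Gamma_{22}-\Gamma_{12}^2)|n|^2+2\Gamma_{12}tt'-\Gamma_{11}t'^2-\Gamma_{22}t^2\\
&=-\Gamma_{12}^2|n|^2+O\big(d^2|t|^2+d^3|t||n|+d^2|n|^2\big),
\end{align*}
which gives (ii).

(iii) For $n=b$, \eqref{eq:identity} gives $|t|\leq C|b|^2$. The previous formula becomes $\det(p_1,p_2,b)^2=-\frac14d^4|b|^2(1+O(1/d_0))$.

(iv) We have
\[
\det\Gamma=2\Gamma_{12}\Gamma_{13}\Gamma_{23}-\Gamma_{11}\Gamma_{23}^2-\Gamma_{22}\Gamma_{13}^2-\Gamma_{33}\Gamma_{12}^2+\Gamma_{11}\Gamma_{22}\Gamma_{33}.
\]
By the triangle inequality, $d_{23}/(d_{12}d_{13})\leq2/\min d_{ij}$, and similarly after a permutation of the indices. Hence $\det\Gamma=-\frac14(d_{12}d_{13}d_{23})^2(1+O(d_0^{-2}))$. Finally, the cofactors of $\Gamma_{11}$ and $\Gamma_{12}$ are $O(d_{23}^4)$ and $O(d_{13}^2d_{23}^2+d_{12}^2)$ respectively, which gives the bound on $\Gamma^{-1}$.
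\end{proof}

\begin{thebibliography}{99}

\bibitem{BKT} D.~B\"attig, H.~Kn\"orrer and E.~Trubowitz. A directional compactification of the complex Fermi surface. \emph{Compositio Math.}, 79:205--229, 1991.

\bibitem{BM} E.~Bierstone and P.~Milman. Semianalytic and subanalytic sets. \emph{Publ. Math. IH\'ES}, 67:5--42, 1988.

\bibitem{Chirka} E.~M. Chirka. \emph{Complex Analytic Sets}. Kluwer, 1989.

\bibitem{CdV} Y.~Colin de Verdi\`ere. Sur les singularit\'es de van Hove g\'en\'eriques. \emph{M\'em. Soc. Math. France}, 46, 1991.

\bibitem{DF} B.~Delourme and S.~Fliss. Guided modes in a hexagonal periodic graph like domain. arXiv:2309.02023.

\bibitem{FW} C.~Fefferman and M.~Weinstein. Honeycomb lattice potentials and Dirac points. \emph{J. Amer. Math. Soc.}, 25:1169--1220, 2012.

\bibitem{FK18} N.~Filonov and I.~Kachkovskiy. On the structure of band edges of 2-dimensional periodic elliptic operators. \emph{Acta Math.}, 221:59--80, 2018.

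\bibitem{FK24} N.~Filonov and I.~Kachkovskiy. On spectral bands of discrete periodic operators. arXiv:2205.10496.

\bibitem{Jarnik} V.~Jarn\'ik. \"Uber die Gitterpunkte auf konvexen Kurven. \emph{Math. Z.}, 24:500--518, 1926.

\bibitem{Kato} T.~Kato. \emph{Perturbation Theory for Linear Operators}. Springer, second edition, 1976.

\bibitem{KirschSimon} W.~Kirsch and B.~Simon. Comparison theorems for the gap of Schr\"odinger operators. \emph{J. Funct. Anal.}, 75:396--410, 1987.

\bibitem{KloppRalston} F.~Klopp and J.~Ralston. Endpoints of the spectrum of periodic operators are generically simple. \emph{Methods Appl. Anal.}, 7:459--463, 2000.

\bibitem{KT} H.~Kn\"orrer and E.~Trubowitz. A directional compactification of the complex Bloch variety. \emph{Comment. Math. Helv.}, 65:114--149, 1990.

\bibitem{Kuchment16} P.~Kuchment. An overview of periodic elliptic operators. \emph{Bull. Amer. Math. Soc.}, 53:343--414, 2016.

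\bibitem{Kuchment23} P.~Kuchment. Analytic and algebraic properties of dispersion relations (Bloch varieties) and Fermi surfaces. What is known and unknown. arXiv:2304.01478.

\bibitem{KP01} P.~Kuchment and Y.~Pinchover. Integral representations and Liouville theorems for solutions of periodic elliptic equations. \emph{J. Funct. Anal.}, 181:402--446, 2001.

\bibitem{KP07} P.~Kuchment and Y.~Pinchover. Liouville theorems and spectral edge behavior on abelian coverings of compact manifolds. \emph{Trans. Amer. Math. Soc.}, 359:5777--5815, 2007.

\bibitem{Liu} W.~Liu. Irreducibility of the Fermi variety for discrete periodic Schr\"odinger operators and embedded eigenvalues. \emph{Geom. Funct. Anal.}, 32:1--30, 2022.

\bibitem{TaoYang} Z.~Tao and M.~Yang. Band edges of periodic Schr\"odinger operators are generically isolated and nondegenerate. arXiv:2608.30189.

\bibitem{Thomas} L.~E. Thomas. Time dependent approach to scattering from impurities in a crystal. \emph{Comm. Math. Phys.}, 33:335--343, 1973.

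\end{thebibliography}

\end{document}
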